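\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CFK}{\mathit{CFK}}
\newcommand{\HFK}{\mathit{HFK}}
\newcommand{\KHI}{\mathit{KHI}}
\newcommand{\SHI}{\mathit{SHI}}
\newcommand{\Ch}{\widehat{C}}
\newcommand{\Ih}{\widehat{I}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\xs}{\mathbf{x}}
\newcommand{\ys}{\mathbf{y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\G}{\Gamma}
\renewcommand{\d}{\partial}
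\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\title{Equivariant singular instantons and the full knot Floer complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Daemi and Scaduto's equivariant singular instanton complex of a knot in $S^3$ is homotopy equivalent, after completion over $\C[[U,V]]$, to the full knot Floer complex. We deduce that equivariant singular instanton homology with constant coefficients is unoriented knot Floer homology, and that the instanton Fr\o yshov invariant of a knot equals $\upsilon-\sigma/2$. The proof attaches a matrix factorization to a trivalent spatial graph by counting instantons, and identifies the factorization of a complete bipartite graph with the grid complex.
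\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The knot Floer homology of Ozsv\'ath--Szab\'o \cite{OS} and Rasmussen \cite{Ras} comes in three main versions: a vector space $\widehat{\HFK}(K)$, a module $\HFK^-(K)$, and a complex $\CFK(K)$ over a polynomial ring in two variables $U,V$, which specializes to the other two. Throughout this paper the coefficients are complex.

The first two versions have counterparts $\KHI(K)$ and $\KHI^-(K)$ in sutured instanton theory, due to Kronheimer--Mrowka \cite{KMsut} and Li \cite{Li}. Ghosh and Zemke \cite{GZ} established a connected sum formula and a skein triangle for $\KHI^-$, and realized it by a finitely generated free complex. Behind their work is Kronheimer and Mrowka's conjecture that the instanton and Heegaard theories agree. Recently Baldwin, Li, Sivek and Ye \cite{BLSY} constructed a spectral sequence from knot Floer homology to instanton knot homology, and the preprint \cite{Iso} announces an isomorphism of the sutured theories.

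The sutured groups correspond to specializations of $\CFK(K)$ in which $UV=0$. Invariants such as $\Upsilon$ are defined using the whole complex. On the instanton side there is also a complex in two variables, the equivariant singular complex $\Ch(K)$ of Daemi and Scaduto \cite{DS}. It is built from traceless $SU(2)$ representations of the knot group, and is free over $\C[T^{\pm1},x]$. Here $T$ records monopole numbers and $x$ is the equivariant parameter. Its formal resemblance to the Heegaard Floer package is noted in \cite{DSclasp}. To our knowledge no identification of the two was known.

\subsection{Results}

Put
\begin{equation}\label{eq:UV}
U=x+2(T-T^{-1}),\qquad V=x-2(T-T^{-1}).
\end{equation}
The completion of $\C[T^{\pm1},x]$ at $(T-1,x)$ is then $\C[[U,V]]$. Our main theorem is as follows.

\begin{thm}\label{thm:main}
For every knot $K\subset S^3$ there is a chain homotopy equivalence
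\[
\Ch(K)\otimes_{\C[T^{\pm1},x]}\C[[U,V]]\ \simeq\ \CFK(K)\otimes_{\C[U,V]}\C[[U,V]].
\]
Here both sides carry their $\Z/2$ gradings and are unrolled into periodic $\Z$-graded complexes.
\end{thm}

The equivalence is not required to be periodic; see Section~\ref{sec:mf}. We make no claim about cobordism maps or Chern--Simons filtrations.

At $U=V=0$ the left side computes $I^\natural(K;\C)\cong\KHI(K)$ \cite{DS,KMunknot}. So we obtain a proof that $\dim\KHI(K)=\dim\widehat{\HFK}(K)$ which does not use \cite{BLSY,Iso}. Along $V=0$ we obtain a free instanton complex computing the completion of $\HFK^-(K)$.

The instanton theory with constant coefficients, $T=1$, lies along the diagonal $U=V$, which is not contained in $\{UV=0\}$. Let $\Ih(K)$ be its equivariant homology, $I(K)$ its irreducible homology (the analogue for knots of Floer's original group), and $h(K)$ its Fr\o yshov invariant. Let $\HFK'(K)=H_*(\CFK(K)/(U-V))$ be the unoriented knot Floer homology of Ozsv\'ath, Stipsicz and Szab\'o \cite{OSS}, and let $\upsilon(K)=\Upsilon_K(1)$, both taken over $\C$. No completion is needed in the next statement.

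\begin{thm}\label{thm:h}
For every knot $K\subset S^3$, there is an isomorphism $\Ih(K)\cong\HFK'(K)$ of $\Z/2$-graded modules over $\C[x]=\C[U]$. Furthermore,
\[
h(K)=\upsilon(K)-\tfrac12\sigma(K)\qquad\text{and}\qquad
\dim I(K)=\dim\Tors\HFK'(K)+\bigl|\upsilon(K)-\tfrac12\sigma(K)\bigr|.
\]
\end{thm}

When the irreducible traceless representations of the knot group are nondegenerate, the last expression is therefore a lower bound for the number of their conjugacy classes.

\subsection{Webs and matrix factorizations}

Kronheimer and Mrowka defined an instanton homology for trivalent graphs, or webs, in characteristic two \cite{KMtait,KMdef}. We orient their moduli spaces and give each edge its own variable. Bubbling at the vertices then yields a matrix factorization in place of a complex.

Our main geometric step shows that each square face of a web produces an infinitesimal symmetry of this factorization. For the complete bipartite graph $K_{n,n}$, these symmetries give a grading which separates the generators and labels them by grid states. A rigidity argument then forces the differential to be the grid differential, with no square blocked. Every knot is a cycle in some $K_{n,n}$, and we recover $\Ch(K)$ by making the variables of the other edges generic.

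Several ingredients have precedents. Separating generators by marking every region of a Heegaard diagram is an idea of Baldwin, Li and Ye \cite{BLY}. Our potentials are signed versions of the graph potentials of Belmans, Galkin and Mukhopadhyay \cite{BGM}. The splitting of a square is analogous to the square relation in \cite{KMtait}. The complex of positive domains was studied by Manolescu and Sarkar \cite{MS}, and for the unblocked grid by Tao \cite{Tao}.

\subsection{Organization}

Sections~\ref{sec:alg} and~\ref{sec:inst} contain background. In Section~\ref{sec:webs} we construct the factorization of a web, and in Section~\ref{sec:local} we study local moves. Section~\ref{sec:rigid} proves the rigidity of the grid differential. In Section~\ref{sec:grid} we compute the factorization of $K_{n,n}$. The main theorems are proved in Section~\ref{sec:proofs}.

\section{Background on matrix factorizations and grids}\label{sec:alg}

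\subsection{Matrix factorizations}\label{sec:mf}

Let $R$ be a power series ring over a field of characteristic zero, with maximal ideal $\fm$. A \emph{factorization} of $W\in\fm$ is a finitely generated free $\Z/2$-graded module $C$ with an odd map $d$ such that $d^2=W$. We allow $W=0$. Write $H(C)$ for the homology of $C/\fm C$. A chain map is a homotopy equivalence if and only if it induces an isomorphism on $H$. Every factorization is homotopy equivalent to a unique \emph{minimal} one, in which $d\equiv0$ modulo $\fm$. Minimal factorizations satisfy the Krull--Schmidt theorem. Until Section~\ref{sec:proofs} we ignore overall parity shifts.

If $t$ is a coordinate, then $[d,\d_td]=\d_tW$, where brackets are graded commutators. For $W\in\fm^2$ the map $\d_td$ induces an operator $\eta_t$ on $H(C)$, and $\eta_t^2=\frac12\d_t^2W(0)$. The linear part of a minimal differential is $\sum t\,\eta_t$.

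Let $\sS$ be the tensor product of the factorizations $(y_i,z_i)$ of $y_iz_i$, for $1\le i\le k$. It has rank $2^k$. Kn\"orrer periodicity \cite{Kn} says that $C\mapsto C\otimes\sS$ is an equivalence from the homotopy category of factorizations of $W$ over $R$ to that of $W+\sum y_iz_i$ over $R[[y,z]]$. The inverse sets $z=0$ and restricts scalars to $R$. This holds also for $W=0$ and in the presence of additional gradings. In particular, for a complex $A$ over $R[[y,z]]$, the inverse takes $A\otimes\sS$ to $A|_{y=z=0}$.

A \emph{rescaling} of a $\Z/2$-graded complex $(C,d_0,d_1)$ is a complex $(C,\lambda d_0,d_1)$ with $\lambda$ a unit. We write $C\approx C'$ if $C'$ is homotopy equivalent to a rescaling of $C$. A rescaling does not change the isomorphism class of the unrolled $\Z$-graded complex.

\subsection{Grid complexes}\label{sec:gridback}

Consider the $n\times n$ toroidal grid, with a variable $u_e$ for each square $e$. Let $r_i$ and $c_j$ be the products of the variables in row $i$ and column $j$. For a function $\phi$ on the squares and a lattice point $p$, put
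\[
\lambda_p(\phi)=\phi_{NE}+\phi_{SW}-\phi_{NW}-\phi_{SE},
\]
using the four squares at $p$. We call $(\lambda_p(\phi))_p$ the \emph{weight} of the monomial $u^\phi$. The monomials of weight zero are the monomials in the $r_i$ and $c_j$.

A \emph{state} is a $\{0,1\}$-valued function on the lattice points which takes the value $1$ exactly once on each horizontal and each vertical circle. A \emph{domain} from $\xs$ to $\ys$ is an integer function $\phi$ with $\lambda_p(\phi)=\xs(p)-\ys(p)$ for all $p$. It is \emph{positive} if $\phi\ge0$. A positive domain of Maslov index $k$ is a juxtaposition of $k$ empty rectangles. For $k=2$, rows and columns have one such decomposition, and all other domains have two \cite{MS,Tao}.

Counting all empty rectangles, with a sign assignment \cite{MOST}, gives a factorization $(G_n,\d)$ freely generated by the states, with
\[
\d^2=\sum r_i-\sum c_j.
\]

Now mark the grid so that it represents a knot $K$. Denote the variables of the marked squares by $O_i,X_i$, where $X_i$ lies in the row of $O_i$ and the column of $O_{i+1}$. Setting the other variables equal to $1$ gives a factorization of
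\begin{equation}\label{eq:hyp}
\sum_{i<n}(O_i-O_{i+1})(X_i-X_n).
\end{equation}
If we also set all $X_i=V$ and restrict scalars to $\C[U,V]$, where $U=O_n$, we get the knot Floer complex in the form of \cite{MOST}. We take a finitely generated free model of it as the definition of $\CFK(K)$. Thus the factorization of \eqref{eq:hyp} is $\CFK(K)\otimes\sS$.

The complex $\CFK(K)$ has two Maslov gradings, in which $(U,V)$ has degrees $(-2,0)$ and $(0,-2)$. It follows that, after any change of coefficient ring, multiplying $U$ and $V$ by units changes $\CFK(K)$ only by a rescaling.

\section{Background on instanton theories}\label{sec:inst}

\subsection{The equivariant complex}\label{sec:DS}

We recall the following from \cite{DS}. The complex $\Ch(K)$ is finitely generated and free over $\C[T^{\pm1},x]$, and has Euler characteristic $1$. It is $\Z/4$-graded with $\deg x=-2$, so the substitution $x\mapsto-x$ changes it by a rescaling. For the right-handed trefoil it has one odd generator and two even generators, and the differential of the odd one is $(T^2-T^{-2},x)$ up to units. This fixes our orientation convention.

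At $T=1$ there is an exact sequence of vector spaces
\begin{equation}\label{eq:triangle}
\Ih(K)\longrightarrow\C[x]\longrightarrow I(K)\longrightarrow\Ih(K)\longrightarrow\C[x],
\end{equation}
in which $I(K)\to\Ih(K)$ is odd and the other maps are even. The map $\Ih(K)\to\C[x]$ is the polynomial part of a nonzero $\C[x]$-linear map $\Ih(K)\to\C((x^{-1}))$. The least degree of a nonzero element in the image of the latter is $-h(K)$. Finally, $\chi(I(K))=\sigma(K)/2$.

Let $L\subset Y$ be a link meeting some closed oriented surface in an odd number of points. Its singular instanton complex $C(Y,L)$ is defined over a Laurent ring with one variable $T_i$ for each component $L_i$ \cite{KMyaft,KMrel}. The Euler class of the $SO(2)$ bundle at a point of $L_i$ defines an operator $v_i$. The connected sum theorem \cite[Sections~6--8]{DS} gives
\begin{equation}\label{eq:sum}
C(Y,K\#L)\simeq\Ch(K)\otimes_{\C[T^{\pm1},x]}C(Y,L),
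\end{equation}
where $K$ is tied into $L_1$, $T$ acts as $T_1$, and $x$ acts as $v_1$. The maps and homotopies in that theorem count instantons on cobordisms which keep the other components of $L$ separate. They may therefore be weighted by the monopole number of each component, just as in \cite[Theorem~7.10]{DS}.

\begin{rem}
Conventions for the signs of Euler classes and monopole numbers do not affect Theorem~\ref{thm:main}. The substitution $x\mapsto-x$ rescales $\Ch(K)$, and $(x,T)\mapsto(-x,T^{-1})$ rescales $\CFK(K)$.
\end{rem}

Let $Z_3=S^1\times(S^2,3\text{ points})$. We use the following facts from \cite{St} and \cite[Sections~2 and~7]{KMrel}. The complex $C(Z_3)$ has two generators, in degrees $0$ and $2$ modulo $4$. They are exchanged by an involution which commutes with the $v_i$. Moreover,
\begin{equation}\label{eq:quad}
v_i^2-4(T_i^2+T_i^{-2})\quad\text{is independent of }i.
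\end{equation}
(The operator called $\delta_i$ in \cite{KMrel} is $\pm v_i/2$.) At $T_i=1$, the operator $\mu(S^2)$ has eigenvalues $\pm1$, and $\mu(pt)=2$.

\subsection{Excision and sutured instanton homology}\label{sec:exc}

Here the coefficients are constant. Let $\omega$ be a $1$-manifold specifying the bundle, and let $S$ be a surface of genus $g$ meeting $L$ in an odd number $N\ge3$ of points. On the generalized $2$-eigenspace of $\mu(pt)$, the eigenvalues of $\mu(S)$ are integers of absolute value at most $2g-2+N$. We call the generalized eigenspace for $2g-2+N$ the \emph{top} eigenspace.

Top eigenspaces are unchanged by excision along such surfaces \cite[Theorem~6.4]{XZ}. For a closed braid with $N$ strands in $S^1\times S^2$, with $\omega$ empty or an arc in a fiber joining two strands, the top eigenspace of the fiber is one-dimensional \cite{St,Xie,XZ}. Excision also holds along tori which miss $L$ and meet $\omega$ in an odd number of points \cite{KMsut,KMunknot,XZ}. Excision maps intertwine the operators $\mu$ of corresponding surfaces.

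If a disk in a balanced sutured manifold meets the sutures in four points, then $\SHI$ is the direct sum of the groups obtained by decomposing along the disk with its two orientations \cite[Corollary~4.3]{GL}, \cite[Proposition~3.3]{BLY}. If every region of a sutured Heegaard diagram meets the boundary, then $\dim\SHI$ equals the number of generators \cite[Section~3]{BLY}.

\section{Webs and matrix factorizations}\label{sec:webs}

In this section we construct the factorization of a web and relate it to the theories of Section~\ref{sec:inst}.

A \emph{web} is a trivalent graph $\G$, possibly with circle components, in a closed oriented $3$-manifold $Y$. We require each component of $Y$ to contain a vertex, or a sphere meeting $\G$ in three points. Our foam cobordisms $(X,\Sigma)$ have orientable facets and no tetrahedral points. Their closed seams have product neighborhoods, and $X$ has no closed components.

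We use the bifold connections of \cite{KMtait}, marked everywhere by the trivial bundle. Equivalently, these are $SU(2)$ connections on the complement, with traceless meridional holonomy, modulo $SU(2)$ gauge transformations. There are no reducible solutions. A connection has an action $\kappa$, and its index is $8\kappa$ plus a constant depending on the cobordism and the limits. It also has a monopole number $\nu_f$ for each facet $f$, the integral of the Euler form of the $SO(2)$ reduction over $f$.

By \cite[Section~2]{KMtait}, bubbling lowers the index by at least two. Equality occurs only for a single bubble of action $1/4$ on a seam, and such a bubble can be glued in exactly four ways. Call tensoring with a real line bundle on the complement of the foam a \emph{flip}. The four gluings are permuted simply transitively by the flips near the seam. Their monopole numbers on the three adjacent facets are the exponents of
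\[
P=T_1T_2T_3+T_1T_2^{-1}T_3^{-1}+T_1^{-1}T_2T_3^{-1}+T_1^{-1}T_2^{-1}T_3,
\]
the polynomial of \cite{KMdef}. Indeed, the standard instanton has Euler number $\pm2$ on the fixed sphere of each involution, a facet is half of that sphere, and a flip changes two signs.

\subsection{Orientations}

Fix a connected cobordism, and connections representing critical points at its ends. Let $\mathcal Z$ be the set of components of the space of connections with these limits, modulo gauge transformations tending to the identity. We can modify a component by adding one of the following bubbles:
\begin{itemize}
\item an instanton $\iota$, with $\kappa=1$;
\item a monopole $m_f$ on a facet, with $\kappa=1/2$ and $\nu_f=2$;
\item a bubble $b_s$ on a seam, with $\kappa=1/4$ and $\nu=(1,1,1)$.
\end{itemize}

\begin{lem}\label{lem:orient}
The determinant line is orientable on each $z\in\mathcal Z$. The set $\mathcal Z$ is a torsor over the abelian group generated by these bubbles, with one relation
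\begin{equation}\label{eq:bubble}
2b_s=m_{f_1}+m_{f_2}+m_{f_3}-\iota
\end{equation}
for each seam $s$, where $f_1,f_2,f_3$ are the adjacent facets.
\end{lem}

\begin{proof}
Gauge transformations take values in $\{\pm1\}$ on the seams, in $U(1)$ on the facets, and in $SU(2)$ elsewhere. Two components thus differ by successive obstructions: one in $\Z/2$ for each seam, one in $\Z$ for each facet, and one in $\Z$ for $X$. These are changed by $b_s$, $m_f$ and $\iota$. The seam parities, the $\nu_f$ and $\kappa$ distinguish all elements of the stated group. This proves the second claim.

For the first, represent a loop by a gauge transformation $g$. It equals $1$ on each seam which is an arc. Suppose it also equals $1$ on the closed seams. Then we may assume $g=1$ near all seams and ends. Delete these neighborhoods, double what remains, and extend $g$ by the identity. Excision reduces the question to a closed $4$-manifold containing an orientable surface, where orientability is known \cite{KMyaft}.

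It remains to treat a transformation supported near a closed seam and invariant under rotation of that seam. By excision we may work on $S^1\times(S^3,\Theta)$, where $\Theta$ is the planar theta graph. There the orientation character of a loop of rotation-invariant connections is the parity of its spectral flow on $(S^3,\Theta)$. This is even, since every bubble has even index.
\end{proof}

Let $\Lambda(z)$ be the complexified orientation line. For each bubble $b$, excision gives an isomorphism $\Lambda(z)\otimes\Lambda(b)\to\Lambda(z+b)$. These isomorphisms commute, because the indices are even. Trivialize the lines of instantons and monopoles by their complex orientations, as one does for links \cite{KMyaft}. Relation \eqref{eq:bubble} then trivializes $\Lambda(b_s)^{\otimes2}$, by a rule which takes place in a small ball.

Choose one of the two square roots of this trivialization along each seam, and call it a \emph{root}. By Lemma~\ref{lem:orient}, the roots identify all the lines $\Lambda(z)$. Since bubbles are local, these identifications are compatible with gluing along ends.

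Changing the identification with the limit at one connected end $Y$ by $-1$ gives a second isomorphism between two of the lines $\Lambda(z)$. It differs from the first by a sign $\epsilon(Y)$, which by excision depends only on the web in $Y$ and its roots. It has three properties.
\begin{enumerate}
\item Changing the root at one vertex changes $\epsilon(Y)$. This is because, on the cylinder, the operation changes the parity of every seam.
\item The product of $\epsilon$ over the ends of a connected cobordism is $1$, because the constant transformation $-1$ acts trivially.
\item If there are no vertices then $\epsilon(Y)=1$, by orientability of the moduli spaces for links.
\end{enumerate}
When $\epsilon=1$ at every end, our orientations descend to the usual moduli spaces.

\subsection{The potential}

Suppose $\epsilon=1$ on each component of $Y$. Assign a variable $T_e$ to each edge. Let $C(\G)$ be generated by the orientation lines of the perturbed critical points. Let $d$ count trajectories of index one with weight $\prod T_e^{\nu_e}$. As in \cite{KMdef}, the generators are normalized by their holonomies along the edges, so that the exponents are integers.

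Consider the trajectories of index two, modulo translation. Their ends are the broken trajectories, together with the constant trajectories with a bubble at a vertex $v$. An end of the second kind is parametrized by the scale of the bubble, and its gluing map induces the excision isomorphism on determinant lines. So its coefficient is independent of the critical point.

The four coefficients at $v$ are equal. To see this, note that flips preserve the orientations of instantons and monopoles, since these depend only on the adjoint bundle. Flips therefore permute the two roots, and so multiply the coefficients by a character of $(\Z/2)^2$. This character is invariant under the rotation of order three about the vertex, and hence is trivial.

It follows that $v$ contributes $\pm cP_v$ to $d^2$. Here $P_v$ is $P$ in the variables at $v$, the constant $c\ne0$ is universal, and the two roots give the two signs. From now on we record a root by this \emph{sign} of the vertex.

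If a seam turns back and joins two vertices of the same end, there is a universal relation between their signs. We determine it using the ball bounded by $\Theta$. By property (2), $C(\Theta)$ is defined for the roots which extend over the ball. It has one generator, so $d=0$, and the two signs are opposite. Thus a choice of roots on a foam amounts to an orientation of its seams.

Call a signed web \emph{balanced} if each component of $Y$ contains equally many vertices of each sign. Joining opposite vertices by $1$-handles gives a cobordism from a balanced web to a link. By properties (1)--(3), $\epsilon=1$ on all components exactly when the web is balanced.

\begin{prop}\label{prop:functor}
For a balanced signed web, $C(\G)$ is a factorization of
\[
W_\G=c\sum_v\operatorname{sign}(v)P_v,
\]
well defined up to homotopy equivalence. A foam cobordism with oriented seams induces a chain map, once edges on a common facet are given the same variable. These maps are functorial up to homotopy and units, and disjoint unions give tensor products.
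\end{prop}

\begin{proof}
We have computed $d^2$. The chain map relation involves solutions of index one. The homotopy and composition relations involve solutions of index zero over a path of metrics and perturbations. In both cases a bubble would leave a solution in a moduli space of negative dimension. So there is no bubbling, and the usual proofs apply. In the composition law, the gluing parameters $\pm1$ contribute equally, because $\epsilon=1$.
\end{proof}

Put $T_e=\exp t_e$. Except in Lemmas~\ref{lem:glue}, \ref{lem:theta} and~\ref{lem:cross}, which hold over the Laurent ring, we work over $R=\C[[t_e]]$. Write $H(\G)=H(C(\G))$.

At a vertex with edges $1,2,3$, define
\[
x_i=\d P/\d t_i,\qquad U_i=x_i+4\sinh t_i,\qquad V_i=x_i-4\sinh t_i.
\]
Since $P=4(\prod\cosh t_i+\prod\sinh t_i)$, direct calculation gives
\begin{equation}\label{eq:vertex}
U_1V_1=U_2V_2=U_3V_3,\qquad U_1=8t_1+\cdots,\qquad V_1=4t_2t_3+\cdots.
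\end{equation}
The $U_i$ are coordinates, so $V_1=gU_2U_3$ with $g(0)=1/16$. Let $\zeta=x_1\d_{t_1}-x_2\d_{t_2}$. Then $\zeta(x_k)=\frac12\d_{t_k}(x_1^2-x_2^2)$, and \eqref{eq:vertex} gives
\begin{equation}\label{eq:zeta}
\zeta(U_1)=4\cosh(t_1)U_1,\qquad\zeta(U_2)=-4\cosh(t_2)U_2,\qquad\zeta(U_3)=0.
\end{equation}
In a web we write $x_{e,v}$, $U_{e,v}$, $V_{e,v}$ for these functions at the endpoint $v$ of an edge $e$.

An edge is \emph{mixed} if its endpoints have opposite signs, and \emph{pure} otherwise. The quadratic part of $W_\G$ is a nondegenerate form in the pure variables. Let $J$ be the ideal of partial derivatives of $W_\G$. For a mixed edge, $U_{e,v}$ and $V_{e,v}$ modulo $J$ do not depend on the endpoint $v$, and we denote them by $U_e$ and $V_e$.

\subsection{Gluing vertices}

If a web meets a sphere $S$ in three points, then $C(Z_3)$ acts on its factorization. The action is given by the cylinder with a neighborhood of $S$ deleted. In particular $C(Z_3)$ is a unital algebra.

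Let $\G'$ be a balanced web obtained from $\G$ by deleting balls around two vertices $v,v'$ and gluing the boundary spheres. Let $\G_\pm$ be the web $\G$ with signs $\pm$ at $v$ and $\mp$ at $v'$. Identify the variables of the glued edges.

\begin{lem}\label{lem:glue}
There are idempotents $\pi_\pm\in C(Z_3)$, with sum $1$ and with difference of degree two, whose images on $C(\G')$ are homotopy equivalent to $C(\G_\pm)$. Here $C(\G_\pm)$ is to be read as zero if $\G_\pm$ is not balanced.
\end{lem}

\begin{proof}
Let $F_\pm$ be the $1$-handle cobordism from $\G_\pm$ to $\G'$, and $F'_\pm$ its reverse. The composite $F'_\pm F_\pm$ becomes a product after cutting along a copy of $(S^3,\Theta)$ and capping with two balls. The module $C(\Theta)$ has rank one and is generated by the ball. So $F'_\pm F_\pm$ is homotopic to a unit multiple of the identity.

The composite $F_\pm F'_\pm$ is the cylinder with a neighborhood of $S$ replaced by $S^1\times(B^3,\text{tripod})$. It is therefore the action of an element $\pi_\pm\in C(Z_3)$. Taking $\G=\Theta$ shows that, after normalization, $\pi_\pm$ is an idempotent of rank one. Its component of degree zero is thus $1/2$, as one sees by taking the trace of multiplication. Changing the root on the closed seam changes the relative sign of the components of degree zero and two. Hence $\pi_++\pi_-=1$.

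If $\G_\pm$ is not balanced, then $v$ and $v'$ lie in distinct components with $\epsilon=-1$. Stretch $F_\pm F'_\pm$ along these two components. The solutions come in pairs which differ by the gluing parameter on one component, and each pair cancels.
\end{proof}

In particular, gluing two balanced webs at vertices of opposite sign tensors their factorizations.

\begin{lem}\label{lem:sutured}
Let $\G\subset S^3$ be a connected web, all of whose edges are mixed. Give its exterior $M$ one meridional suture for each edge. Then $\dim H(\G)=\dim\SHI(M,\gamma)$.
\end{lem}

\begin{proof}
Adding a disjoint copy of $(S^3,\Theta)$ changes neither side. So we may assume that the number $k$ of positive vertices is odd. Glue the positive vertices to the negative ones to obtain a link $L$ in a connected manifold $Y$, containing spheres $S_1,\dots,S_k$. Using an Euler circuit, we can arrange that $L$ is connected. After changing the gluing along $S_1$ by a transposition, $L$ has two components, and both meet $S_1$.

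The operator $\mu(S_i)$ is the action of $\pm(\pi_+-\pi_-)$, with a universal sign. By Lemma~\ref{lem:glue} and the $\Z/4$ grading, $H(\G)$ is isomorphic to the simultaneous top eigenspace of the $\mu(S_i)$. Excision with $Z_3$ lets us take $\omega$ to be an arc parallel to $S_1$ which joins the two components.

Choose a closed braid $L_2\subset S^1\times S^2$ with two components, whose winding numbers are the intersection numbers of the components of $L$ with $\bigcup S_i$. Give it a matching arc $\omega_2$. Apply torus excision along the boundaries of the neighborhoods of $L$ and $L_2$, matching meridians with meridians. The solid tori form two copies of $S^1\times(S^2,2\text{ points})$ with an arc, and each has one-dimensional homology. The exteriors form a closure $Y'$ of $(M,\gamma)$, whose auxiliary surface is a sphere with $3k$ holes. Its distinguished surface $\bar R$ has $-\chi(\bar R)=k+(3k-2)$, which is the sum of the top eigenvalues. So $H(\G)$ is the top eigenspace of $\mu(\bar R)$ for the bundle $\omega\cup\omega_2$.

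One component of $L$ meets $\bigcup S_i$ an odd number of times. A further excision with $T^3$ adds its longitude to the bundle data, as in \cite[Section~7]{KMsut}. The resulting bundle is odd on $\bar R$ and is supported in the product part of the closure. The top eigenspace is then $\SHI(M,\gamma)$.
\end{proof}

\subsection{Knotted theta graphs}

Let $K\#\Theta_\pm$ be the theta graph with $K$ tied into its first edge, with its two balanced choices of signs.

\begin{lem}\label{lem:theta}
There is a homotopy equivalence
\[
C(K\#\Theta_+)\oplus C(K\#\Theta_-)\ \simeq\ \Ch(K)|_{T=T_1,\,x=x_1}\oplus\Ch(K)|_{T=T_1,\,x=-x_1}.
\]
On each side the second summand is a rescaling of the first.
\end{lem}

\begin{proof}
Changing all roots multiplies the identification for a bubble of index $2j$ by $(-1)^j$. Up to a change of basis, this multiplies $d$ by $\sqrt{-1}$. Together with Section~\ref{sec:DS}, this proves the last claim. By Lemma~\ref{lem:glue} and \eqref{eq:sum}, it remains to show that $v_1$ is diagonalizable on $C(Z_3)$ with eigenvalues $\pm x_1$.

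We can write $v_i$ as a Laurent polynomial $f_i$ times the involution. A class of index two on $\mathbb R\times Z_3$ is obtained by moving a seam bubble across the $1$-handle cobordism, and then adding instantons and monopoles of total index zero. So every exponent of $f_i$ is a triple of odd integers with sum $3$ modulo $4$. By \eqref{eq:quad},
\[
(f_1+f_2)(f_1-f_2)=4AB,\qquad A=T_1T_2-T_1^{-1}T_2^{-1},\quad B=T_1T_2^{-1}-T_1^{-1}T_2.
\]
Unique factorization in $\C[T_i^{\pm2}]$ shows that the two factors on the left are $\{2mA,2m^{-1}B\}$ or $\{2m,2m^{-1}AB\}$, where $m$ is a scalar times a monomial.

In either case $f_1$ involves exactly two powers of $T_3$, and they are mutually inverse. By symmetry the same holds for $f_i$ and $T_j$ whenever $i\ne j$. This excludes the second case and shows that $m$ involves only $T_3$. Then $f_1$ involves only $T_2^{\pm1}$, and by symmetry only $T_3^{\pm1}$. The congruence now gives $f_1=\lambda T_3A+\lambda^{-1}T_3^{-1}B$ with $\lambda\in\C^\times$. Comparison with the same formula for the pair $(1,3)$ gives $\lambda=\lambda^{-1}$. Hence $f_1=\pm x_1$.
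\end{proof}

\subsection{Crossing changes}

\begin{lem}\label{lem:cross}
There is a Laurent polynomial $a(T,T')$ with the following properties.
\begin{enumerate}
\item $a(T,T)$ is a unit times $T^2-T^{-2}$, and the linear term of $a$ is a nonzero multiple of $t+t'$.
\item If $\G$ and $\G'$ differ by a crossing change between edges $e$ and $e'$, possibly equal, then $C(\G)\simeq C(\G')$ after inverting $a(T_e,T_{e'})$.
\end{enumerate}
\end{lem}

\begin{proof}
Blowing up the double point in the trace of the crossing change gives maps in both directions. Each composite is the map of a product cobordism modified by a finger move. We apply Kronheimer's finger move formula \cite{Kr}; see also \cite{KMras,DSclasp}.

That formula is local. One stretches along the boundary of a ball containing the move, which meets the foam in two sheets and misses the seams. The count is multiplied by the degrees of the restriction maps, from the moduli spaces of the modified ball to the flat connections on its boundary. Index these degrees by the monopole numbers of the two sheets, and let $a$ be their generating function. Both composites are then homotopic to $a(T_e,T_{e'})\cdot\id$.

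The cited formula is the stated value of $a(T,T)$. The move is symmetric in the two sheets, so $a$ is symmetric up to a unit. This gives its linear term.
\end{proof}

\section{Local moves}\label{sec:local}

\subsection{Tangles}

A \emph{tangle} is a signed trivalent graph in a ball, with endpoints on the boundary and at least one vertex. Its potential $w$ is the sum of the contributions of its vertices. Let $X,X'$ be tangles with the same endpoints and the same total sign. Put
\[
\Hom(X,X')=H(\overline X\cup X'),
\]
where the mirror $\overline X$ has the opposite signs.

The usual pair-of-pants cobordisms define composition, and the ball $X\times[0,1]$ defines both a unit and a trace. The scalar ambiguities in Proposition~\ref{prop:functor} are coherent under gluing, and we absorb them to obtain a $\Z/2$-graded category. The pairing $(f,g)\mapsto\tr(gf)$ is perfect, since its cobordism is a cylinder with both ends incoming.

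If $\G'$ is obtained from $\G$ by replacing $X$ with $X'$, the same construction gives a chain map
\begin{equation}\label{eq:action}
F\colon C(\overline X\cup X')\otimes C(\G)\to C(\G'),
\end{equation}
compatible with units and composition. The internal edges of $X$ and of $X'$ have independent variables here, even if $X=X'$.

Suppose $X=X'$, and call the two sets of internal variables $q'$ and $q$. Use minimal models, and put $\cA=C(\overline X\cup X)|_{q'=q}$. The unit is a cycle $\one\in\cA$. Define $\boldsymbol\eta_i=(\d_{q_i}d)\one$, differentiating before setting $q'=q$. Then
\begin{equation}\label{eq:deta}
d\boldsymbol\eta_i=(\d_{q_i}w)\one.
\end{equation}
The map $\Phi(a)=F(a)F(\one)^{-1}$ is a chain map $\cA\to\End(C(\G))$. Differentiating the chain map identity for \eqref{eq:action} with respect to $q_i$ gives
\begin{equation}\label{eq:Phi}
\Phi(\one)=\id,\qquad\Phi(\boldsymbol\eta_i)=\d_{q_i}d+[d,k_i]
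\end{equation}
for some $k_i$. In particular, the operator $\eta_{q_i}$ on $H(\G)$ is the action of an element $\eta_i\in\End(X)$.

Let $I$ be an H-shaped tangle, with any signs. Its flat connections form an embedded circle in the smooth part of the pillowcase. So $\overline I\cup I$ has a single Morse--Bott circle of critical points. Therefore
\begin{equation}\label{eq:circle}
\End(I)\text{ is either zero, or has one even and one odd generator.}
\end{equation}

\subsection{Pure edges}

\begin{lem}\label{lem:IH}
\begin{enumerate}
\item Suppose $\G'$ is obtained from $\G$ by an I--H move on a pure edge. Let $a$ and $b$ be the old and new variables. Then $C(\G)\simeq C(\G')$ under a substitution $b=\pm a+(\text{higher order terms})$. This substitution preserves $J+(U_e)$ for each mixed edge $e$.
\item Inserting a digon of mixed edges into a mixed edge, so that the two adjacent edges become pure, doubles $\dim H$.
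\item If a cycle of pure edges bounds a disk whose interior misses $\G$, then $H(\G)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $I,I'$ be the two tangles. The web $\overline I\cup I'$ is a tetrahedron. It has a unique flat $SO(3)$ connection, with holonomy $(\Z/2)^2$, and its eight lifts fall into two conjugacy classes. These are nondegenerate, since the orbifold is spherical. So the factorization has the form $(f,g)$, where $fg=w_{I'}-w_I$.

A flip exchanges the two generators and fixes the point $t=0$. The continuation map between two small perturbations is diagonal and invertible. Hence $f(0)=0$ if and only if $g(0)=0$, so both vanish. The quadratic part of $fg$ is a nonzero multiple of $b^2-a^2$. Thus $f$ and $g$ have linear terms proportional to $b\pm a$.

We have shown that $\Hom(I,I')\ne0$, so $\End(I)\neq0$. Since $\eta_a^2\ne0$, statement \eqref{eq:circle} shows that every nonzero homogeneous element of $\End(I)$ is invertible. The same holds for $I'$. By duality, every nonzero homogeneous element of $\Hom(I,I')$ is then an isomorphism.

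Solve $f=0$ for $b$. On this locus one generator is a cycle, and \eqref{eq:action} turns it into the equivalence in (1). Differentiating $w_I=w_{I'}$ on this locus shows that the functions $x_{e,v}$ at the four ends agree modulo $J$. This completes (1).

The operation in (2) is gluing a vertex to $\overline I\cup I$, so (2) follows from Lemma~\ref{lem:glue}. For (3), use I--H moves to shorten the cycle to a loop bounding a disk. The other edge at its vertex has a null-homotopic meridian, so there are no flat connections.
\end{proof}

\subsection{Splitting a square}

Let $Q$ be a planar square with one leg at each corner and with alternating signs. Denote the variables of its sides by $q_1,\dots,q_4$ in cyclic order, and the variable of the leg between $q_i$ and $q_{i+1}$ by $m_i$.

Define an H-shaped tangle $N_1$ as follows. It has a positive vertex above the plane, joined to the endpoints of the legs at the positive corners. It has a negative vertex below the plane, joined to the other two endpoints. The two vertices are joined by a vertical edge, with variable $u$. Let $N_0$ be the reflection of $N_1$ in the plane.

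We always embed $K_{n,n}$ in the join $S^3=S^1*S^1$, with positive vertices on the first circle, negative vertices on the second, and straight edges. Its sutured exterior has as Heegaard diagram the $n\times n$ grid with a hole in each square. The webs $\overline N_1\cup Q$ and $\overline N_0\cup Q$ are $K_{3,3}$ and its mirror image.

Decomposing a sutured exterior along the face of $Q$, with its two orientations, replaces $Q$ by $N_0$ and by $N_1$. Section~\ref{sec:exc}, Lemma~\ref{lem:sutured} and \eqref{eq:circle} therefore give
\begin{equation}\label{eq:dims}
\begin{gathered}
\dim\Hom(N_j,Q)=6,\qquad\dim\End(Q)=12,\\
\dim\End(N_j)=2,\qquad\dim\Hom(N_0,N_1)=4.
\end{gathered}
\end{equation}

\begin{lem}\label{lem:K33}
Let $C$ be the minimal model of $C(\overline N_j\cup Q)$, with potential $W$.
\begin{enumerate}
\item The nine operators $\eta_e$ on $H(C)$ are linearly independent.
\item Suppose $\phi$ is an odd endomorphism with $[d,\phi]=D\cdot\id$, which induces $\alpha\eta_u$ on $H(C)$ for some $\alpha\in\C$. Then $D\equiv\alpha\,\d_uW$ modulo $\fm^3$.
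\end{enumerate}
\end{lem}

\begin{proof}
The leading term of $W$ is a multiple of $\sum r_i-\sum c_j$. By the rule of Sarrus, this is the determinant of a generic $3\times3$ matrix. So $W$ is irreducible.

The differential is a pair $(A,B)$ of $3\times3$ matrices with entries in $\fm$, and $\det A\det B=W^3$. After exchanging them if necessary, $\det A$ is a unit times $W$. The generic determinant is not a polynomial in fewer than nine linear forms. Hence the entries of $A$ are coordinates, which proves (1).

For (2), subtract from $\phi$ a combination $\sum\alpha_e\d_ed$ so as to kill the block which points in the same direction as $A$. Then $\alpha_u(0)=\alpha$, and the other $\alpha_e$ vanish at the origin. The remaining block $Z$ satisfies $ZA=(D-\sum\alpha_e\d_eW)\id$. Taking determinants shows that $W$ divides this scalar.
\end{proof}

\begin{lem}\label{lem:split}
We have $Q\cong N_0\oplus N_1$, up to shifts. Let $e_0,e_1\in E=\End(Q)$ be the idempotents, and let $\theta_j=\eta_u\in\End(N_j)=e_jEe_j$. Put $E'=e_0Ee_1\oplus e_1Ee_0$. Then
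\[
\theta_j^2=0,\qquad\theta_jE'=E'\theta_j=0,\qquad E'E'\subseteq\C\theta_0+\C\theta_1,
\]
and $\eta_1,\dots,\eta_4,\theta_0,\theta_1$ is a basis of the odd part of $E$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:K33}, there is a homogeneous $f\in\Hom(N_j,Q)$ with $f\theta_j\ne0$. The potential has no $u^2$ term, so $\End(N_j)=\C[\theta_j]/\theta_j^2$. By duality there is a homogeneous $g$ with $gf\theta_j\ne0$. Then $gf$ is invertible, and $N_j$ is a summand of $Q$.

By \eqref{eq:dims}, $N_0$ and $N_1$ are not isomorphic. Their endomorphism rings are local, so $N_0\oplus N_1$ is a summand of $Q$. Again by \eqref{eq:dims}, it accounts for all of $E$.

A composite $N_j\to N_{1-j}\to N_j$ cannot be invertible, so it is a multiple of $\theta_j$. Duality then shows that $\theta_j$ annihilates $E'$.

Finally, $\eta_1,\dots,\eta_4,\theta_1$ act on $Ee_1=\Hom(N_1,Q)$ as five of the nine operators in Lemma~\ref{lem:K33}, up to sign. The element $\theta_0\ne0$ acts as zero. So these six elements are independent. The odd part of $E$ has dimension six, because a factorization of a nonzero potential has equal even and odd ranks.
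\end{proof}

\subsection{The symmetry of a square}

\begin{define}
A \emph{symmetry} of a minimal model of $C(\G)$ is a pair $(\xi,\nabla)$ of the following kind. The continuous derivation $\xi$ of $R$ kills $W_\G$, preserves $\fm$, and preserves $J+(U_e)$ for every mixed edge $e$. The even $\C$-linear operator $\nabla$ commutes with $d$ and satisfies $\nabla(fs)=\xi(f)s+f\nabla s$.
\end{define}

\begin{prop}\label{prop:square}
If $\G$ contains $Q$, then $C(\G)$ has a symmetry such that:
\begin{enumerate}
\item the linear part of $\xi$ is $\varepsilon\sum(-1)^iq_i\d_{q_i}$, for a universal sign $\varepsilon$;
\item $\nabla$ acts on $H(\G)$ by an element of $e_1+E'$.
\end{enumerate}
\end{prop}

\begin{proof}
We work in the complex $\cA=E\otimes\C[[q,m]]$ of the tangle $Q$. Since $d\one=0$, the part of its differential which is linear in $q$ is the commutator with $\sum q_i\eta_i$. By Lemma~\ref{lem:split}, the odd part of $\cA$ has basis $\boldsymbol\eta_i,\theta_0,\theta_1$. By duality we can choose a basis $y_1,\dots,y_4$ of the even part of $E'$ such that the $\theta_1$-coefficient of $dy_i$ is
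\begin{equation}\label{eq:dy}
q_i+(\text{linear in }m)+(\text{higher order terms}).
\end{equation}

\emph{Step 1: we construct an even $h\in\cA$ with $h(0)\in e_1+E'$ and $dh=\sum\xi_i\boldsymbol\eta_i$.}

By \eqref{eq:deta}, $\one$ and the $\boldsymbol\eta_i$ span a subcomplex. An odd cycle of the quotient is an element $\theta=a_0\theta_0+a_1\theta_1$ with $d\theta=D\one$ for some function $D$. Apply Lemma~\ref{lem:K33}(2) to $\Phi(\theta)$ acting on $C(\overline N_j\cup Q)$. For both $j=0$ and $j=1$ we get
\begin{equation}\label{eq:D}
D\equiv\gamma_ja_j(0)(m_1m_3-m_2m_4)\pmod{\fm^3},
\end{equation}
where $\gamma_j$ is a nonzero constant. In particular $\theta_1$ is not a cycle of the quotient. The odd cycles of the quotient include the nonzero elements $dy_i$, so they form a module of rank one. As a kernel of a map of free modules over a factorial ring, this module is free. Let $\theta$ now denote a generator.

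For every even $b\in\cA$ we can write $db=g(b)\theta+\sum b_i\boldsymbol\eta_i$. The four functions \eqref{eq:dy} are coprime and divisible by $a_1$. So $a_1$ is a unit, and \eqref{eq:D} shows that $D\notin(q_1,\dots,q_4)$. On the other hand, $d^2b=0$ gives
\[
g(b)D=-\sum b_i\,\d_{q_i}w\in(q_1,\dots,q_4).
\]
The membership holds because $x_1$ vanishes when $t_1=t_2=0$. Hence $g(b)\in(q_1,\dots,q_4)$ for all $b$. By \eqref{eq:dy}, the $g(y_i)$ generate this ideal. We can therefore subtract a combination of the $y_i$ from $e_1$ to obtain an element $h$ with $g(h)=0$.

\emph{Step 2: we identify $\xi=\sum\xi_i\d_{q_i}$.}

From $d^2h=0$ we get $\xi(w)=0$. Let $\bar x_i$ be the average of the two functions $x_{e,v}$ on the $i$th side, and put
\[
\xi_Q=\tfrac14\sum(-1)^i\bar x_i\d_{q_i}.
\]
Up to a constant factor, $\bar x_i\d_{q_i}w$ is the difference of the products $U_{e,v}V_{e,v}$ at the positive and negative ends of that side. So \eqref{eq:vertex} gives $\xi_Q(w)=0$.

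We claim that every relation among the $\d_{q_i}w$ is a combination of $\xi_Q$ and the Koszul relations. By successive approximation, it suffices to check this for the leading forms. After absorbing constants into the $m_i$, these are
\[
f_i=m_{i-1}q_{i-1}+m_iq_{i+1}.
\]
The ideal
\[
(f_1,f_2,f_3,q_4)=(q_2,q_4,f_2)\cap(q_4,m_1,m_2)
\]
is an intersection of two primes, and neither contains $f_4$. So in any relation the coefficient of $f_4$ lies in this ideal. It can be removed using $\sum(-1)^iq_if_i=0$ and the Koszul relations. What remains is Koszul, since $f_1,f_2,f_3$ is a regular sequence. This proves the claim.

Thus $\xi\equiv f\xi_Q$ modulo vector fields with coefficients in the ideal of the $\d_{q_i}w$, for some function $f$. By \eqref{eq:zeta}, $\xi$ preserves each ideal $J+(U_e)$. Now compare the terms linear in $q$ in the equation $dh=\sum\xi_i\boldsymbol\eta_i$. Modulo $\theta_0,\theta_1$ this gives $[\eta_i,e_1]=(-1)^if(0)\eta_i$. The commutator with $e_1$ has eigenvalues $\pm1$ on $E'$, so $f(0)=\pm1$.

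\emph{Step 3: we define $\nabla$.}

By \eqref{eq:Phi}, $[d,\Phi(h)-\sum\xi_ik_i]=\xi(d)$. Therefore $\nabla=\xi+\Phi(h)-\sum\xi_ik_i$ commutes with $d$. It acts on $H(\G)$ as $h(0)$.
\end{proof}

\section{Rigidity of the grid differential}\label{sec:rigid}

This section is purely algebraic. Let $\cP$ be the complex over $\Z$ spanned by the positive domains between states, graded by Maslov index, with differential $[\d,\,\cdot\,]$. The following is the cohomological form of a computation of Tao \cite{Tao}, which extends \cite[Proposition~3.4]{MS}. We include a proof.

\begin{lem}\label{lem:domains}
We have $H^*(\cP)=\Z[r]\cdot\id$, where $r$ has index two and is represented by any row or column.
\end{lem}

\begin{proof}
Index rows and columns by $0,\dots,n$, with $n$ identified with $0$. Regard states as permutations, and put $\rk_x(i,j)=\#\{k\le j:x_k\le i\}$. With the rows numbered in the appropriate direction, a domain from $x$ to $y$ has the form
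\[
\phi(i,j)=a_i+b_j-c+\rk_y(i,j)-\rk_x(i,j),\qquad a_0=a_n=b_0=b_n=c.
\]
Filter $\cP$ by the multiplicities $(a,b,c)$, and then by the length of $x$. A graded piece is spanned by the set $\mathcal Y$ of those $y$ for which $\phi\ge0$.

Let $s_j$ be an adjacent transposition. If $\mathcal Y$ is invariant under $y\mapsto ys_j$, then the piece is acyclic: after filtering by the multiplicities outside column $j$, the differential matches $y$ with $ys_j$. This applies whenever the inequalities in column $j$ follow from the others. The same holds for rows.

We have $\phi(i,j)-\phi(i,j\pm1)\ge b_j-b_{j\pm1}-1$. So a piece with nonzero homology has $b_j\le b_{j\pm1}$ for $0<j<n$. Thus $b_1=\dots=b_{n-1}=:b$, and likewise $a_1=\dots=a_{n-1}=:a$. Put $k=a+b-c$. There are three cases.
\begin{itemize}
\item If $k\ge1$, the inequalities in column $1$ are automatic. If $k\le-2$, they cannot hold.
\item If $k=0$, then $\mathcal Y$ is the Bruhat interval below $x$. It is invariant under $s_j$ for any descent $j$ of $x$. So only $x=y=\id$ survives.
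\item If $k=-1$, positivity forces $y_1=x_n=1$ and $y_n=x_1=n$. The remaining entries again range over a lower Bruhat interval. So only $x=(1\,n)$, $y=\id$ survives.
\end{itemize}

Let $u_0$ be the variable of the corner square. The surviving domains are $r_0^bc_0^a$ and $u_0r_0^bc_0^a$. Hence the inclusion of the $\Z[r_0,c_0]$-span of $\id$ and $u_0\d_{u_0}\d$ into $\cP$ is a quasi-isomorphism. The lemma now follows from the identity $[\d,u_e\d_{u_e}\d]=r_i-c_j$, for $e$ in row $i$ and column $j$.
\end{proof}

\begin{prop}\label{prop:rigid}
Let $(C,d)$ be a factorization over $\C[[u_e]]$ with basis the states, in which $d$ is a sum of positive domains of odd index. Suppose the lowest order term of its potential $W$ is $\beta^2(\sum r_i-\sum c_j)$, with $\beta\in\C^\times$. Then $(C,d)\cong(G_n,\beta\d)$ after a change of coordinates which preserves weights and is tangent to the identity.
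\end{prop}

\begin{proof}
Write $d=d_1+d_3+\cdots$ and $W=W_2+W_4+\cdots$ according to index. We have $d_1^2=W_2$, and a column has a unique decomposition. So every rectangle of width one has nonzero coefficient in $d_1$.

The same is true for all empty rectangles, by induction on width. Consider $[0,m]\times[0,l]$ with $m>1$, and let $(1,k)$ be a point of its initial state, so that $l<k<n$. This rectangle followed by $[0,1]\times[l,k]$ is the same domain as $[0,1]\times[0,k]$ followed by $[1,m]\times[0,l]$. The two products of coefficients must cancel, and the second is nonzero by induction.

The ratios of the coefficients of $d_1$ and $\beta\d$ therefore form a $1$-cocycle in $\cP\otimes\C^\times$. It is a coboundary by Lemma~\ref{lem:domains}. After rescaling the basis we have $d_1=\beta\d$.

Suppose inductively that $d=\beta\d+d_k+\cdots$ with $k\ge3$. Then $[\beta\d,d_k]=W_{k+1}\cdot\id$. By Lemma~\ref{lem:domains}, $W_{k+1}$ vanishes when all $r_i$ and $c_j$ are set equal. Hence $W_{k+1}=\sum g_eu_e\d_{u_e}W_2$, where each $g_e$ has weight zero and index $k-1$.

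After the substitution $u_e\mapsto(1-g_e)u_e$, the term $d_k$ is a cocycle. It has odd index, so it is a coboundary. It can be removed by conjugating with the identity plus a term of index $k-1$. The index of a positive domain is at most its area, so this process converges.
\end{proof}

\section{The factorization of $K_{n,n}$}\label{sec:grid}

\subsection{Statement}

A \emph{model} of a spatial bipartite graph is a web obtained by replacing each vertex with an unknotted trivalent tree in a small ball. All vertices of the tree receive the sign of the original vertex. Such trees correspond to pants decompositions of a punctured sphere. So any two models are related by I--H moves on pure edges \cite{Hat}.

In a model of $K_{n,n}$ the mixed edges correspond to the squares of the grid, and there are $2n(n-3)$ pure edges. The lattice points $p$ correspond to the tetrahedra of the join. The four edges around $p$ bound a disk in that tetrahedron, and in a suitable model they form a copy of $Q$. We identify these squares with $Q$ compatibly with the translations of the grid, and so that the vertices of $N_1$ lie next to the core circles of the same sign. We then orient the grid torus, by a rule independent of $n$, so that the linear part in Proposition~\ref{prop:square} is
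\[
\ell_p=\sum_e\lambda_p(e)\,t_e\d_{t_e}.
\]

\begin{thm}\label{thm:grid}
Let $\G$ be a model of $K_{n,n}$, with $n\ge4$. There are coordinates $u_e,y_k,z_k$ on $R$ and a constant $\beta\ne0$ such that
\[
C(\G)\simeq(G_n,\beta\d)\otimes\sS.
\]
Modulo $\fm^2$, we have $u_e\equiv t_e$, and the $y_k,z_k$ are combinations of the pure variables. If $y_k,z_k$ are given weight zero, then the ideals $J+(U_e)$ are homogeneous.
\end{thm}

The proof occupies the rest of this section. It is by induction, using only the consequence
\begin{equation}\label{eq:rank}
\dim H(\G)=2^{n(n-3)}\,n!
\end{equation}
of the previous case. For $n=3$ this equality is part of \eqref{eq:dims}.

\subsection{Constructing the grading}

For each $p$, Proposition~\ref{prop:square} and Lemma~\ref{lem:IH}(1) give a symmetry of $C(\G)$ with linear part $\ell_p$. Its eigenvalues on $H(\G)$ lie in $\{0,1\}$. The multiplicity of $1$ is the dimension of $H$ for the web in which $Q$ is replaced by $N_1$. That web is a model of $K_{n-1,n-1}$ with $2(n-2)$ edges doubled. By Lemma~\ref{lem:IH}(2) and induction, the multiplicity is
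\begin{equation}\label{eq:mult}
2^{2(n-2)}\,2^{(n-1)(n-4)}\,(n-1)!=2^{n(n-3)}(n-1)!.
\end{equation}
In particular $H(\G)\ne0$.

Next let $p,p'$ be nonadjacent points of one horizontal or vertical circle. Choose a model containing both squares, using parallel planar trees at the two vertices of $K_{n,n}$ which they share. The two symmetries commute on $H(\G)$, since they act in disjoint balls. Replacing both squares by $N_1$ joins the two parallel trees twice. This creates a cycle of pure edges which bounds a disk. By Lemma~\ref{lem:IH}(3),
\begin{equation}\label{eq:joint}
\text{the joint eigenvalue $(1,1)$ does not occur.}
\end{equation}

Let $\mathfrak g$ be the Lie algebra of symmetries whose linear part lies in the span $\mathfrak t$ of the $\ell_p$. It is closed under Jordan decomposition, taken in the finite-dimensional quotients by powers of $\fm$. So is its image $\bar{\mathfrak g}\subseteq\mathfrak t\oplus\mathfrak{gl}(H(\G))$. Fix a maximal toral subalgebra $\mathfrak s\subseteq\bar{\mathfrak g}$. All such subalgebras are conjugate \cite[Chapter~VII, \S5]{Bou}. Hence the semisimple parts of the symmetries above, singly or in commuting pairs, can be conjugated into $\mathfrak s$. This preserves their linear parts and their joint eigenvalues.

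Choose an element of $\mathfrak s$ on which no nonzero integral combination of the weights of $\mathfrak s$ vanishes. Lift it to a semisimple symmetry, and choose eigencoordinates on $R$ and an eigenbasis of the minimal model. Then $d$, $W_\G$ and the ideals $J+(U_e)$ are homogeneous for $\mathfrak s$.

Completing the square preserves homogeneity. So we obtain coordinates $u_e,y_k,z_k$ with the stated linear terms, in which $W_\G=\overline W(u)+\sum y_kz_k$. Kn\"orrer periodicity gives
\[
C(\G)\simeq\overline C\otimes\sS,
\]
where $\overline C$ is a homogeneous minimal factorization of $\overline W$, and $\sS$ has rank $2^{n(n-3)}$.

\begin{lem}\label{lem:lead}
The lowest order term of $\overline W$ is $\beta^2(\sum r_i-\sum c_j)$, with $\beta\ne0$. Modulo $J$, the function $V_e$ is a unit times the product of the $U_{e'}$ over the other squares $e'$ in the row of $e$.
\end{lem}

\begin{proof}
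Restrict to the smooth subvariety on which the derivatives of $W_\G$ in the pure variables vanish. There $U_{a,v}=-V_{a,v'}$ for each pure edge $a$ with endpoints $v,v'$. Apply the identity $V_1=gU_2U_3$ repeatedly in one tree. This expresses $V_{e,v}$ as a unit times the product of the functions $U$ at the other leaves. The constant term of the unit is $(-1)^{n-3}16^{2-n}$, for every tree. This proves the second claim.

For a mixed edge, $\d_{t_e}W_\G$ is $c$ times the difference of the two functions $V_{e,v}$. So the restriction of $W_\G$ has a lowest order term of the stated form. On this subvariety the $y_k$ and $z_k$ lie in $\fm\cdot(\d_u\overline W)$. Hence the restriction has the same lowest order term as $\overline W$.
\end{proof}

\subsection{Identifying the generators}

Split $\overline C$ into eigenspaces of the kernel of $\mathfrak s\to\mathfrak t$. On each summand, a lift of $\ell_p$ to $\mathfrak s$ defines a grading $A_p$, unique up to a constant. Normalize it to have minimum zero. Then it takes values in $\{0,1\}$. Moreover, if $A_p=1$ on a generator, then every lift with eigenvalues in $\{0,1\}$ has eigenvalue $1$ on that generator.

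Each generator thus determines a set of \emph{occupied} points, those with $A_p=1$. By \eqref{eq:mult} and \eqref{eq:joint}:
\begin{enumerate}
\item[(a)] each point is occupied by at most $(n-1)!$ generators;
\item[(b)] any two points of one circle which are occupied by the same generator are adjacent.
\end{enumerate}
If $u^\phi\ys$ occurs in $d\xs$, then $\lambda_p(\phi)=A_p(\xs)-A_p(\ys)$ for all $p$.

By Lemma~\ref{lem:lead}, $d^2\xs$ contains $c_j\xs$. So $d\xs$ contains a term $u^\phi\ys$, where $\phi$ is a proper nonempty subset of column $j$. At the two ends of an interval of $\phi$, the (left, right) values of $A(\xs)$ are $(1,0)$ and $(0,1)$. In $\ys$ these patterns are exchanged. Call this a \emph{move} in column $j$. Moves exist in every row as well. In particular, every circle contains an occupied point.

Suppose $\xs$ occupies two points of a horizontal circle. By (b) they are $(i,j)$ and $(i,j+1)$. Make a move in the column between them. By (b), its ends are at heights $i\pm1$. After reflecting our notation if necessary, $\xs$ also occupies $(i+1,j)$, and does not occupy $(i+1,j+1)$. The same reasoning, applied to the vertical pair $(i,j),(i+1,j)$, shows that $\xs$ occupies $(i+1,j-1)$. After the move, $(i+1,j-1)$ and $(i+1,j+1)$ are both occupied. Since $n\ge4$, this contradicts (b). Vertical circles are treated in the same way.

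Every generator therefore determines a state. Moves are adjacent transpositions, so each nonzero summand contains all $n!$ states. By (a), the total rank is at most $n!$. Hence $\overline C$ has exactly one generator for each state, which proves \eqref{eq:rank}. Moves change parity, so $d$ is a sum of positive domains of odd index. Proposition~\ref{prop:rigid} now completes the proof of Theorem~\ref{thm:grid}. \qed

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Localizing at a knot}

Represent $K$ by a grid of size $n\ge4$. The marked squares form a Hamiltonian cycle of $K_{n,n}$. Its knot type $K^*$ is either always $K$ or always the mirror of $K$, depending on the orientation chosen in Section~\ref{sec:grid}. Choose a model $\G$ in which the two marked edges at each tree share a vertex. Then the marked edges form a cycle of $\G$.

In the coordinates of Theorem~\ref{thm:grid}, let $\fp$ be the ideal generated by the $y_k$, the $z_k$, and the $u_e$ of the marked squares. Let $F$ be the fraction field of the power series ring in the unmarked variables. The completed localization $\widehat R_\fp$ is a power series ring over $F$ in the generators of $\fp$.

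Since $K$ is a knot, recording the multiplicities at the markings embeds the lattice of periodic domains as a direct summand of $\Z^{2n}$. The unmarked variables can therefore be removed from $G_n$ by rescaling the generators and the marked variables by elements of $F^\times$. Call the rescaled variables $O_i,X_i$. By Section~\ref{sec:gridback},
\begin{equation}\label{eq:local}
C(\G)\otimes\widehat R_\fp\simeq(\CFK(K),\beta\d)\otimes\sS,
\end{equation}
where $\sS$ now includes the factors for \eqref{eq:hyp}. Put
\[
\cO=\widehat R_\fp/J=F[[O,X]].
\]

\begin{lem}\label{lem:coords}
In $\cO$, each $U_e$ is a unit times $u_e$. If $e$ is marked by $O$, then $U_e$ and $V_e$ are unit multiples of $O$ and $X$ respectively. The ideal $\fp$ depends only on the abstract signed graph $\G$ and its marked cycle.
\end{lem}

\begin{proof}
Let $U'$ be the component of $U_{e,v}$ with the same weight as $u_e$. It lies in $J+(U_e)$ and has linear term $8u_e$. So modulo $J$ it is a unit times $U_e$. Every other monomial in the $u$'s of this weight is $u_e$ times a Laurent monomial of positive degree in the $r_i$ and $c_j$. All $r_i$ and $c_j$ equal $OX$ in $\cO$. This proves the first claim. The second follows from Lemma~\ref{lem:lead}.

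Thus $\fp$ contains one function $U_{e,v}$ for each marked edge, and the derivatives of $W_\G$ in the pure variables. Their linear terms show that these elements generate $\fp$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Take a grid of size $n$ for the unknot. Choose a model $\G_0$ for it which is isomorphic to $\G$ as an abstract signed graph with a marked cycle. This identifies the rings and potentials of $\G$ and $\G_0$. By Lemma~\ref{lem:coords}, it also identifies the ideals $\fp$.

Apply \eqref{eq:local} to $\G_0$. It shows that the minimal model of $C(\G_0)\otimes\widehat R_\fp$ has the same rank as $\sS$. By Kn\"orrer periodicity it is $\sS$, up to shift, in the coordinates of $\G$ as well.

Tie $K^*$ into an edge $e$ of $\G_0$ which is marked by $O$. After an isotopy, $K^*\#\G_0$ and $\G$ agree on the marked cycle and on the trees. They therefore differ by crossing changes between mixed edges, each involving at least one unmarked edge. The linear terms of the corresponding elements in Lemma~\ref{lem:cross} show that none lies in $\fp$. Lemma~\ref{lem:glue} now gives, over $\widehat R_\fp$,
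\[
C(\G)\simeq C(K^*\#\G_0)\simeq C(K^*\#\Theta_+)\otimes C(\G_0)\simeq C(K^*\#\Theta_+)\otimes\sS.
\]
Here $\Theta_+$ carries the variables at the positive endpoint of $e$. Compare with \eqref{eq:local} and cancel $\sS$. Up to shift, we obtain
\[
C(K^*\#\Theta_+)\otimes\cO\approx\CFK(K)|_{U=O,\,V=X}\approx\CFK(K)|_{U=U_e,\,V=V_e}.
\]
The second step uses Lemma~\ref{lem:coords}.

Under the substitution $T=T_1$, $x=x_1$, the functions \eqref{eq:UV} become $U_e$ and $V_e$. So we may write $\cO=F[[U,V]]$. Lemma~\ref{lem:theta} gives an isomorphism of minimal models over this ring,
\begin{equation}\label{eq:double}
\Ch(K^*)\oplus\Ch(K^*)'\cong\CFK(K)'\oplus\CFK(K)'',
\end{equation}
where primes denote rescalings. No parity shifts occur, since all four summands have Euler characteristic $1$.

We now descend from $F$ to $\C$. Consider the coefficients of this isomorphism, of the rescaling units, and of their inverses. They generate a $\C$-subalgebra of $F$ of countable dimension. Its quotient by a maximal ideal is a field of countable dimension over $\C$, and so equals $\C$. Applying this homomorphism to the coefficients gives \eqref{eq:double} over $\C[[U,V]]$.

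By the Krull--Schmidt theorem, the completed minimal models of $\Ch(K^*)$ and $\CFK(K)$ have the same indecomposable summands, with multiplicity, up to rescaling. Their unrolled complexes are therefore isomorphic.

Finally, for the right-handed trefoil, both $\Ch$ and $\CFK$ have nonzero differential from odd to even degree. For the mirror, the differential of $\CFK$ goes the other way. Hence $K^*=K$. \qed

\subsection{Proof of Theorem~\ref{thm:h}}

We first show that no information is lost by completing along $T=1$. Shrink the first edge of $K\#\Theta_\pm$ to a short arc. The graph can then be unknotted by crossing changes which involve only the second and third edges. By Lemma~\ref{lem:cross}, its complex has one-dimensional homology at $(T_1,T_2,T_3)=(1,s,s)$ whenever $s^4\ne1$.

At this point $x_1=(s-s^{-1})^2$, and $\pm x_1$ ranges over all of $\C^\times$. By Lemma~\ref{lem:theta}, $\Ch(K)$ has one-dimensional homology at $T=1$ for every $x\ne0$. So $\Ih(K)$ has rank one, and its torsion is supported at $x=0$. The same is true of the graded module $\HFK'(K)$. Theorem~\ref{thm:main} identifies their completions, so the modules are isomorphic.

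Let $\mathcal T$ be the common torsion submodule, and write $h=h(K)$. In \eqref{eq:triangle}, the map $\Ih(K)\to\C[x]$ has kernel $\mathcal T\oplus\C^{\max(h,0)}$ and cokernel $\C^{\max(-h,0)}$. The copies of $\C$ lie in even degree. Hence
\begin{equation}\label{eq:froy}
\dim I(K)=\dim\mathcal T+|h|,\qquad\tfrac12\sigma(K)=-h-\chi(\mathcal T).
\end{equation}
It remains to show that $\chi(\mathcal T)=-\upsilon(K)$.

Let $M$ and $A$ be the Maslov and Alexander gradings. Along the line $V=1$, the homology of $\CFK(K)$ is one-dimensional at every point. So the ranks of the two halves of the differential are constant there. Let $\rho$ be the rank from odd to even degree, minus the rank from even to odd degree.

At $(U,V)=(0,1)$ the complex is graded by $M$, and its homology lies in degree zero. Summing over generators gives $\sum(-1)^MM=-\rho$. The symmetry of the Alexander polynomial gives $\sum(-1)^MA=0$.

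The complex $\CFK(K)/(U-V)$ is graded by $\delta=M-A$, with $U$ and the differential both of degree $-1$. It splits into one even generator of degree $\upsilon(K)$, and pairs $a\mapsto U^kb$ with $k=1+\delta(b)-\delta(a)$. Therefore
\[
\chi(\mathcal T)=\sum_{\text{pairs}}(-1)^{M(b)}k=\rho+\sum(-1)^M\delta-\upsilon(K)=-\upsilon(K).
\]
Substituting into \eqref{eq:froy} proves both formulas. \qed

\end{document}
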